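\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{que}[thm]{Question}
\newtheorem*{rem*}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\cc}{\mathcal{C}}
\newcommand{\pp}{\mathcal{P}}

\begin{document}

\title{No character variety detects all essential surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every connected essential surface in a 3--manifold is known to be detected by the $\SL_n$--character variety for some $n$. We show that $n$ cannot be bounded. For each $n$ we construct infinitely many hyperbolic Haken homology spheres whose $\SL_m$--character varieties are finite for all $m\le n$ and in every characteristic.
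\end{abstract}

\maketitle

\section{Introduction}

Culler and Shalen \cite{CS} discovered that a curve of $\SL_2(\C)$--characters of a 3--manifold group forces the manifold to contain an essential surface. Each ideal point of the curve determines an action on a tree, and the surfaces dual to this action are said to be \emph{detected}. Hara and Kitayama \cite{HK} extended the construction to $\SL_n(\C)$, with a building in place of the tree. Garden and Tillmann \cite{GT} extended it to $\SL_2$ in positive characteristic.

Let $M$ be a compact orientable 3--manifold and $\F$ an algebraically closed field. We write $X_n(M,\F)$ for the $\SL_n(\F)$--character variety of $\pi_1(M)$. Its points are the conjugacy classes of semisimple representations. In every version of the theory, $X_n(M,\F)$ can detect a surface only if it contains a curve.

For $n=2$ the method misses surfaces. Motegi \cite{Mo} found undetected tori in graph manifolds, and Boyer and Zhang \cite{BZ} found closed hyperbolic Haken manifolds with finite character variety. Strict boundary slopes that are not strongly detected were found by Schanuel and Zhang \cite{SZ} in graph manifolds, and by Chesebro and Tillmann \cite{CT} in hyperbolic knot complements. Later examples also escape non-integral representations \cite{CKT}, or remain undetected in every characteristic \cite{GT,GMT}.

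All of these results concern $2\times2$ matrices, and the failure disappears when larger matrices are allowed. Friedl, Kitayama and Nagel \cite{FKN} proved that every connected essential surface is detected by $X_n(M,\C)$ for some $n$. Their curve is induced from a finite cover in which the surface has a non-separating lift, so their $n$ depends on the surface. This leaves the following question.

\begin{que}
Is there an $n$ such that every connected essential surface in every 3--manifold $M$ is detected by $X_m(M,\C)$ for some $m\le n$?
\end{que}

One can also ask for much less.

\begin{que}
Is there an $n$ such that every closed hyperbolic Haken manifold $M$ contains at least one surface detected by $X_m(M,\F)$, for some $m\le n$ and some $\F$?
\end{que}

Both questions have a negative answer.

\begin{thm}\label{thm:main}
For every $n$ there are infinitely many hyperbolic Haken integral homology 3--spheres $M$ such that $X_m(M,\F)$ is finite for every $m\le n$ and every algebraically closed field $\F$. In particular, none of these varieties detects an essential surface in $M$.
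\end{thm}

Here is an outline of the proof, which occupies Sections \ref{sec:manifolds} and \ref{sec:finite}. No character variety is computed. The surfaces are supplied by Higman's group $Q$, which is an amalgam and has no non-trivial finite quotient. Hiding a phenomenon from linear representations inside such a group is a familiar device; see for instance \cite{BL}. We take a homology sphere whose group maps onto $Q$, and reglue it along a Heegaard surface of large genus. The gluing map is a product $T_{c_1}^{k_1}\cdots T_{c_L}^{k_L}$ of Dehn twists about separating curves that die in $Q$. The group of the resulting manifold $M_k$ still maps onto $Q$, so $M_k$ contains an essential surface. Moreover, $M_k$ is a Dehn filling of a hyperbolic link exterior that does not depend on $k$.

Finiteness follows from two statements about the cores of this filling. First, if $k$ avoids a certain hypersurface, then the eigenvalues of the cores are constant on every irreducible family of representations. This is an analogue, for all $n$ and all fields, of Hatcher's finiteness theorem for boundary slopes \cite{Ha} (see also \cite{Ti}). Its proof uses the $K_2$--symbol of the boundary, as in \cite{CCGLS}, and it plays the role that Dehn filling plays in \cite{BZ}. Second, the curves $c_j$ can be chosen so that the eigenvalues of the cores determine the character.

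The difficulty is that the hypersurface depends on the curves, while the homotopy classes of the cores depend on $k$. We overcome it by working over $\Z$. A representation over a finite field does not notice a twist whose exponent is sufficiently divisible. Hence each pass through one fixed list of curves can be made to lower the dimension of the set of pairs of representations not yet told apart. The exponents obtained in this way are Zariski dense. The list itself comes from a way of using linear algebra to remove double points of curves on a surface of large genus.

\begin{rem*}
Let $M$ be as in the theorem. If $G\subset\SL_n(\F)$ is reductive, then the $G$--character variety of $M$ is also finite, because its map to $X_n(M,\F)$ is a finite morphism \cite{Vi,Ma}. Moreover, if $\F$ has positive characteristic, then every representation $\pi_1(M)\to\mathrm{GL}_n(\F)$ has finite image. Indeed, applying automorphisms of $\F$ shows that all eigenvalues are algebraic over the prime field. So the image is a finitely generated linear torsion group.
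\end{rem*}

The theorem is about closed manifolds and ideal points. It does not settle the question from \cite{CT} of whether a small knot can have an undetected strict boundary slope, and it leaves the next two questions open.

\begin{que}
Is there an $n$ such that every strict boundary slope of every hyperbolic knot is strongly detected by the $\SL_n(\C)$--character variety?
\end{que}

\begin{que}
Is there, for every $n$, a closed hyperbolic Haken manifold all of whose representations into $\SL_n(\C)$ have algebraic integer traces?
\end{que}

\section{Haken homology spheres from Higman's group}\label{sec:manifolds}

This section constructs the manifolds $M_k$ and shows that they are hyperbolic and Haken.

\subsection{Setup}

Higman's group
\[
Q=\langle\, q_1,q_2,q_3,q_4 \mid q_i^{-1}q_{i+1}q_i=q_{i+1}^2,\ i\in\Z/4\,\rangle
\]
has no non-trivial finite quotient and is a non-trivial amalgamated free product; see \cite{Hi} or \cite[I.1.4]{Se}.

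Let $P$ be an oriented surface of genus $h\ge4$ with one boundary component, and let $a_1,b_1,\dots,a_h,b_h$ be standard generators of $\pi_1(P)$. Map $\pi_1(P)$ onto $Q$ by sending $a_i$ to $q_i$ for $i\le4$, and all other generators to $1$. Then $\partial P$ maps to $1$.

The product $V=P\times[-1,1]$ is a handlebody. Its boundary $\Sigma$ has genus $2h$, and the curve $\beta=\partial P\times\{0\}$ divides $\Sigma$ into two copies $P_\pm$ of $P$. Put $\pi=\pi_1(\Sigma)$, let
\[
f\colon \pi\longrightarrow\pi_1(V)=\pi_1(P)\longrightarrow Q
\]
be the composition, and put $N=\ker f$.

We picture $\Sigma$ as the union of a central disc, $2h$ pairs of interlaced bands (the \emph{handles}) and a capping disc. The cores of the bands are the copies of $a_i$ and $b_i$ in $P_\pm$, and word length refers to these generators. With the exception of eight handles, both generators of each handle lie in $N$. The subgroup $N$ is normally generated by words of length at most five. These are the generators that lie in $N$, the words identifying the two copies of $a_1,\dots,a_4$, and Higman's relators.

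A \emph{kernel curve} is a simple closed curve on $\Sigma$ whose conjugacy class lies in $N$. Let $\cc$ be the set of isotopy classes of essential separating kernel curves. It contains $\beta$.

For a simple closed curve $c$, let $T_c$ denote a Dehn twist about $c$ supported away from the base point, and also the induced automorphism of $\pi$. The power $T_c^k$ changes a loop by inserting conjugates of $c^{\pm k}$. Hence, for any homomorphism $\rho$ defined on $\pi$,
\begin{equation}\label{eq:twist}
\rho(c)^k=1\quad\Longrightarrow\quad\rho\circ T_c^k=\rho .
\end{equation}
In particular, twists about kernel curves preserve $f$. They therefore permute the kernel curves, and they permute $\cc$.

\begin{lem}\label{lem:sphere}
If $h$ is large enough, there is a product $\psi$ of Dehn twists about kernel curves in $P_+$ such that $V\cup_\psi V$ is an integral homology sphere.
\end{lem}

\begin{proof}
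Identify $P_+$ with $P$. For $\psi$ supported in $P$, the group $H_1(V\cup_\psi V)$ is the cokernel of $\psi_*-1$ on $H_1(P)$. Suppose that each $a_i$ is homologous to a kernel curve $a_i'$ in $P$, and put $\psi=\prod_i T_{a_i'}T_{b_i}$. Then $\psi_*$ acts on each summand $\langle a_i,b_i\rangle$ with determinant $1$ and trace $1$, so $\psi_*-1$ is invertible.

For $i>4$ take $a_i'=a_i$. For $i\le4$, one of Higman's relators or its inverse gives an immersed curve in the first four handles that lies in $N$ and is homologous to $a_i$. Each double point can be removed by sliding an unused handle up to it and sending the two strands over the two bands. This produces a kernel curve in the class $a_i+z$, where $z$ is a combination of the $a_j$ and $b_j$ with $j>4$.

Let $x$ be one of these $a_j$ or $b_j$. A band sum $x'$ of the disjoint curves $b_i$ and $x$ is a kernel curve in the class $b_i\pm x$. The homeomorphism $T_{x'}T_{b_i}^{-1}T_x^{-1}$ adds to $a_i+z$ the class $\pm x$ and a multiple of $b_i$. That multiple can be removed by a power of $T_{b_i}$. Repeated use of these homeomorphisms and their inverses reduces $z$ to $0$.
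\end{proof}

Two curves \emph{fill} $\Sigma$ if no essential simple closed curve can be isotoped off each of them. A sequence $c_1,\dots,c_L$ in $\cc$ is \emph{admissible} if $L\ge4$, $c_1=c_L=\beta$, and any two consecutive terms fill $\Sigma$.

\begin{lem}\label{lem:admissible}
Every finite subset of $\cc$ is contained in an admissible sequence.
\end{lem}

\begin{proof}
Choose disjoint arcs that cut $P$ into a disc. Their doubles form a multicurve $\mathcal A$ of meridians of $V$, and these are kernel curves. The complement of $\mathcal A\cup\beta$ consists of two discs, neither of which is a bigon. So $\theta=T_{\mathcal A}T_\beta^{-1}$ is pseudo-Anosov \cite{Th3}, and it permutes $\cc$.

Pseudo-Anosov maps have positive translation length on the curve complex \cite{MM}. Hence, given $\gamma_1,\dots,\gamma_t\in\cc$ with $t\ge1$, some curve $c=\theta^r(\beta)$ fills $\Sigma$ with $\beta$ and with each $\gamma_i$. The sequence $\beta,c,\gamma_1,c,\dots,c,\gamma_t,c,\beta$ is admissible.
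\end{proof}

\subsection{The manifolds $M_k$}

Fix $\psi$ as in Lemma \ref{lem:sphere} and an admissible sequence $c_1,\dots,c_L$. Write the homology sphere of that lemma as
\[
V\ \cup\ \big(\Sigma\times[1,L]\big)\ \cup_\psi\ V,
\]
and let $E$ be the exterior of the link with components $c_j\times\{j\}$. On the $j$-th boundary torus, let $\lambda_j$ be the longitude given by the level surface and let $\mu_j$ be the meridian. For $k=(k_1,\dots,k_L)\in\Z^L$, let $M_k$ be obtained by filling $E$ along the slopes $\mu_j\lambda_j^{k_j}$.

We orient the $\mu_j$ so that the $j$-th filling reglues the $j$-th level by $T_{c_j}^{k_j}$. Put $\varphi_0=\mathrm{id}$ and
\[
\varphi_j=T_{c_1}^{k_1}\circ\dots\circ T_{c_j}^{k_j}.
\]
Then $M_k=V\cup_{\varphi_L\psi}V$. The inclusion of the first copy of $V$ gives an epimorphism $\pi\to\pi_1(M_k)$. It takes $\varphi_{j-1}(c_j)$ to a conjugate of $\lambda_j$, which is the core of the $j$-th filling.

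\begin{lem}\label{lem:hyperbolic}
The interior of $E$ has a complete hyperbolic structure of finite volume.
\end{lem}

\begin{proof}
Let $S_j=E\cap(\Sigma\times\{j\})$. Cutting $E$ along the $S_j$ gives two copies of $V=P\times[-1,1]$, with the cutting surface as horizontal boundary, and $L-1$ copies of $\Sigma\times[0,1]$. These pieces are irreducible and contain no incompressible tori, and the $S_j$ are incompressible in them. So $E$ is irreducible and the $S_j$ are incompressible in $E$.

Let $T$ be an incompressible torus that meets the $S_j$ minimally. It is cut into incompressible annuli, none of which is parallel into an $S_j$. In a product, an incompressible annulus with boundary in the horizontal boundary is either vertical or parallel into the horizontal boundary \cite[\S3]{Wa}.

There are no vertical annuli in $\Sigma\times[j,j+1]$, since $c_j$ and $c_{j+1}$ fill. So each annulus in that piece is parallel to a neighbourhood of $c_j$ in the lower level, or of $c_{j+1}$ in the upper level. It follows that $T$ meets only one $S_j$, and meets it in curves parallel to $\partial S_j$. Any annulus in a copy of $V$ is then vertical and parallel to $\partial P\times[-1,1]$. Thus all the annuli can be pushed into a collar of the $j$-th boundary torus, and $T$ is boundary parallel.

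An atoroidal Seifert fibred space has at most three boundary components, whereas $L\ge4$. Thurston's hyperbolisation theorem for Haken manifolds \cite{Th2} now applies.
\end{proof}

\begin{pro}\label{pro:haken}
Each $M_k$ is an integral homology sphere. If all $|k_j|$ are large, then $M_k$ is hyperbolic and Haken. Any sequence of such $k$ with $\min_j|k_j|\to\infty$ gives infinitely many different manifolds.
\end{pro}

\begin{proof}
Twists about separating curves act trivially on $H_1(\Sigma)$, so $M_k$ has the homology of $V\cup_\psi V$. By Lemma \ref{lem:hyperbolic} and the hyperbolic Dehn surgery theorem \cite{Th1}, $M_k$ is hyperbolic when all $|k_j|$ are large, and its volume tends to that of $E$ strictly from below.

The map $f$ kills the meridians of $V$, and $f\circ\varphi_L\circ\psi=f$ by \eqref{eq:twist}. So $f$ descends to an epimorphism $\pi_1(M_k)\to Q$. Hence $\pi_1(M_k)$ acts on a tree without inversions and without a global fixed point, and $M_k$ contains an essential surface \cite[Proposition 2.3.1]{CS}.
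\end{proof}

\section{The character varieties of $M_k$ are finite}\label{sec:finite}

It remains to choose $h$, the sequence $c_1,\dots,c_L$ and the coefficients $k$ in terms of $n$.

\subsection{Some lemmata}

The first two lemmata control the eigenvalues of the cores. Put $\varepsilon_j=1$ if $(\lambda_j,\mu_j)$ is a positive basis for the boundary orientation of $\partial E$, and $\varepsilon_j=-1$ otherwise.

Let $\F$ be algebraically closed and let $\rho\colon\pi_1(E)\to\SL_n(\F)$ be a representation. The commuting matrices $\rho(\lambda_j)$ and $\rho(\mu_j)$ can be made upper triangular simultaneously. Denote their diagonal entries by $l_{ji}$ and $m_{ji}$, for $1\le i\le n$. We write $K_2(\F)$ additively.

\begin{lem}\label{lem:symbol}
In $K_2(\F)$ one has $\sum_j\varepsilon_j\sum_i\{l_{ji},m_{ji}\}=0$.
\end{lem}

\begin{proof}
For commuting $A,B\in\SL_n(\F)$, let $A\star B\in K_2(\F)$ be the commutator of their lifts to the stable Steinberg group. Pulling back the Steinberg extension by $\rho$ gives a class in $H^2(E;K_2(\F))$. Up to an overall sign, its value on the $j$-th boundary torus is $\varepsilon_j\,\rho(\lambda_j)\star\rho(\mu_j)$. These tori sum to zero in $H_2(E)$. So it suffices to prove that $A\star B=\sum_i\{l_i,m_i\}$ for commuting triangular matrices with diagonal entries $l_i$ and $m_i$.

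The pairing $\star$ is bimultiplicative and invariant under conjugation, and the formula holds for diagonal matrices \cite[\S8]{Mi}. Let $A=A_sA_u$ and $B=B_sB_u$ be the Jordan decompositions. The four factors commute. We may assume that $A_s$ and $B_s$ are diagonal and that $A_u$ and $B_u$ are upper unitriangular.

The Steinberg extension splits over the unitriangular group \cite[\S9]{Mi}, so $A_u\star B_u=0$. Let $H$ be the product of the groups $\SL(W)$, where $W$ runs over the joint eigenspaces of $A_s$ and $B_s$. Then $H$ is perfect and contains $A_u$ and $B_u$. The maps $X\mapsto A_s\star X$ and $X\mapsto X\star B_s$ are homomorphisms from $H$ to an abelian group, so they vanish. Therefore $A\star B=A_s\star B_s$.
\end{proof}

\begin{lem}\label{lem:filling}
There is a non-zero polynomial $p\in\Q[t_1,\dots,t_L]$, depending only on $E$ and $n$, with the following property. Suppose that $p(k)\ne0$, that $\F$ is an algebraically closed field with a valuation $v\colon\F^\times\to\R$, and that $\rho\colon\pi_1(M_k)\to\SL_n(\F)$ is a representation. Then every eigenvalue of every $\rho(\lambda_j)$ has valuation zero.
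\end{lem}

\begin{proof}
Call $k$ \emph{bad} if the conclusion fails for some $(\F_k,v_k,\rho_k)$, and suppose that no polynomial works. For $p\ne0$, the sets $\{k\text{ bad}: p(k)\ne0\}$ are then non-empty, and the family of these sets is closed under finite intersections. Choose an ultrafilter containing all of them and form ultraproducts.

We obtain an algebraically closed field $\F$, an ordered field ${}^*\R$, a valuation $v\colon\F^\times\to{}^*\R$ and a representation $\rho\colon\pi_1(E)\to\SL_n(\F)$. The coordinates $k_j$ define elements $\kappa_j\in{}^*\R$, and these are algebraically independent over $\Q$ by the choice of the ultrafilter. Put $x_{ji}=v(l_{ji})$. Not all of the $x_{ji}$ are zero, and the filling relations give
\[
v(m_{ji})=-\kappa_jx_{ji}.
\]

By algebraic independence, the field ${}^*\R$ has a derivation $\delta$ with $\delta\kappa_j=\varepsilon_j$ for all $j$. For $a,b\in\F^\times$ define
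\[
\langle a,b\rangle=v(a)\,\delta\big(v(b)\big)-v(b)\,\delta\big(v(a)\big).
\]
This pairing is bimultiplicative. It vanishes on $(a,1-a)$, because either $v(a)=v(1-a)$ or one of these two values is zero. By Matsumoto's theorem \cite[\S11]{Mi}, it defines a homomorphism $K_2(\F)\to{}^*\R$.

Now
\[
\langle l_{ji},m_{ji}\rangle=-x_{ji}\,\delta(\kappa_jx_{ji})+\kappa_jx_{ji}\,\delta(x_{ji})=-\varepsilon_jx_{ji}^2 .
\]
So Lemma \ref{lem:symbol} gives $\sum_{j,i}x_{ji}^2=0$. This is impossible in an ordered field.
\end{proof}

The third lemma shows that the curves in $\cc$ carry enough information when the genus is large. Making a curve simple with the help of handles that a homomorphism kills is classical, and such handles are central to the stabilisation arguments of \cite{DT}. A linear representation need not kill any handle, so we use linear combinations of curves instead.

\begin{lem}\label{lem:span}
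For every $d$, the following holds once $h$ is large enough. Let $A$ be an algebra of dimension at most $d$ over a field, and let $\rho\colon\pi\to A^\times$ be a homomorphism. Let $\tau$ be a linear form on $A$ with $\tau(1)=0$ and $\tau(ab)=\tau(ba)$. If $\tau\rho$ vanishes on every element that represents a curve in $\cc$, then it vanishes on $[N,N]$.
\end{lem}

\begin{proof}
Put $D=d^2$ and $B=A\otimes A^{\mathrm{op}}$. Define a homomorphism $\sigma\colon\pi\to B^\times$ by $\sigma(w)=\rho(w)\otimes\rho(w)^{-1}$. We use two claims, which are proved afterwards.

\medskip
\noindent\textbf{Claim 1}\quad The linear span of $\sigma(N)$ is spanned by the images of the elements of $N$ of length at most $\ell=D(2D+5)$.
\medskip

Let $\Gamma$ be a graph with one vertex and $2d$ loops $e_i$. Give the vertex the cyclic order for which the thickening of $\Gamma$ has a single boundary curve, reading $[e_1,e_2]\cdots[e_{2d-1},e_{2d}]$. A \emph{drawing} is a generic immersion $\gamma\colon\Gamma\to\Sigma$ that respects this cyclic order and sends each loop into $N$. Its only singularities are transverse double points away from the vertex. Write $\partial\gamma$ for the image of the boundary word. A connected subsurface of $\Sigma$ is \emph{spare} if it has one boundary component and all of its loops lie in $N$.

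\medskip
\noindent\textbf{Claim 2}\quad If a drawing $\gamma$ has $s$ double points and misses a spare subsurface of genus $2Ds$, then $\tau\rho(\partial\gamma)=0$.
\medskip

The spans of the images under $\rho$ of products of $1,2,3,\dots$ commutators of elements of $N$ form an increasing chain. The chain is constant from its first repetition on, hence from its $d$-th term on. Also, $\rho([u,u'])$ is a bilinear function of $\sigma(u)$ and $\sigma(u')$. By Claim 1 it is therefore enough to show that $\tau\rho(w)=0$ for
\[
w=[u_1,u_2]\cdots[u_{2d-1},u_{2d}],
\]
where each $u_i\in N$ has length at most $\ell$.

Let $\Sigma_0$ be the union of the central disc, the eight exceptional handles, and the at most $2d\ell$ handles that occur in the $u_i$. Then $w=\partial\gamma$ for a drawing $\gamma$ in the interior of $\Sigma_0$. Up to homeomorphism, the possibilities for $(\Sigma_0;u_1,\dots,u_{2d})$ lie in a finite list that does not depend on $h$. So $\gamma$ can be chosen with at most $s$ double points, where $s$ depends only on $d$.

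The closure of $\Sigma\setminus\Sigma_0$ is spare and has genus at least $2h-2d\ell-8$. For large $h$ this exceeds $2Ds$, and Claim 2 applies.
\end{proof}

\begin{proof}[Proof of Claim 1]
Let $B_j$ be the span of the elements $\sigma(gug^{-1})$, where $u\in N$ has length at most five and $g$ has length at most $j$. If $B_j=B_{j+1}$, then $B_j$ is invariant under conjugation by $\sigma(\pi)$. This happens for some $j\le D$, so $B_D$ contains the images of all conjugates of all such $u$.

Since $1\in B_D$, the powers of the subspace $B_D$ form an increasing chain, which is constant from its $D$-th term on. The words $u$ normally generate $N$, so that term is the span of $\sigma(N)$.
\end{proof}

\begin{proof}[Proof of Claim 2]
We use induction on $s$. If $s=0$, then $\partial\gamma$ is the boundary of a regular neighbourhood of an embedded graph. It is thus a separating kernel curve, which is either trivial or in $\cc$.

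Suppose that $s>0$. The boundary curve of the thickened graph runs along both sides of every edge. Following it from any point leads to a double point, so every complementary region of $\gamma$ has a corner at a double point. Join the spare subsurface to a double point by an arc in the complement of $\gamma$.

Split the spare subsurface into two disjoint spare subsurfaces of genera $m=2D$ and $2D(s-1)$, so that the arc ends on the first and misses the second. Let $R$ be a regular neighbourhood of the first subsurface, the arc and the double point.

View $R$ as a disc around the double point with $m$ pairs of interlaced bands attached in one quadrant. On the boundary of the disc we see, in cyclic order, the points
\[
p_1,\quad x_1^-,y_1^-,x_1^+,y_1^+,\quad\dots,\quad x_m^-,y_m^-,x_m^+,y_m^+,\quad p_2,\ p_3,\ p_4 .
\]
The two strands of $\gamma$ are the chords $p_1p_3$ and $p_4p_2$. The bands run from $x_i^-$ to $x_i^+$ and from $y_i^-$ to $y_i^+$, and they define loops $x_i,y_i\in N$. Since $\tau$ is invariant under conjugation, we may take the double point as base point. For $I\subset\{1,\dots,m\}$, let $x_I$ and $y_I$ be the products of the $x_i$ and of the $y_i$ over $i\in I$, in increasing order.

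Suppose that $I$ and $J$ are non-empty and that $\max I=\min J=j$. Replace the first strand by the path that starts at $p_1$, runs over the bands $x_i$ with $i\in I$ in increasing order, and ends at $p_3$. Replace the second by the path that starts at $p_4$, runs over the bands $y_i$ with $i\in J$ in increasing order, and ends at $p_2$. Inside the disc both paths follow chords.

None of these chords cross. The chords of the first path other than $x_j^+p_3$ cut off disjoint intervals between $p_1$ and $x_j^-$, so they are nested inside the chord $p_4y_j^-$. The chords of the second path other than $p_4y_j^-$ cut off disjoint intervals between $y_j^+$ and $p_2$, so they are nested inside $x_j^+p_3$. Finally, $p_4y_j^-$ and $x_j^+p_3$ are disjoint.

We obtain a drawing $\gamma_{I,J}$ with $s-1$ double points that misses the second spare subsurface. By induction, $\tau\rho(\partial\gamma_{I,J})=0$.

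The boundary word runs along each strand once in each direction. So $\partial\gamma_{I,J}$ arises from $\partial\gamma$ by inserting $x_I$, $x_I^{-1}$, $y_J$ and $y_J^{-1}$ at four fixed places. Hence there is a bilinear form $\Phi$ on $B$ such that
\[
\Phi(1,1)=\tau\rho(\partial\gamma)
\quad\text{and}\quad
\Phi\big(\sigma(x_I),\sigma(y_J)\big)=0\ \text{ whenever }\max I=\min J .
\]

Let $U_j$ be the span of the $\sigma(x_I)$ with $I\subset\{1,\dots,j\}$, including the empty product. Then $U_j=U_{j-1}+U_{j-1}\sigma(x_j)$. If $U_j=U_{j-1}$, then $U_{j-1}\sigma(x_j)=U_{j-1}$ by comparing dimensions. In that case $1$ is a linear combination of the $\sigma(x_I)$ with $\max I=j$. The equality $U_j=U_{j-1}$ fails for fewer than $D$ values of $j$.

The same argument, run downwards from $m$ and with multiplication on the left, applies to the $y_J$. It shows that, with fewer than $D$ exceptional values of $j$, the element $1$ is a linear combination of the $\sigma(y_J)$ with $\min J=j$. Since $m=2D$, some $j$ has both properties. Therefore $\Phi(1,1)=0$.
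\end{proof}

\subsection{The choice of coefficients}

Fix $n$. Fix $h$ so large that Lemma \ref{lem:sphere} holds, and that Lemma \ref{lem:span} holds with $d=2\cdot4^n$.

Let $\pp$ be the scheme of pairs of homomorphisms $\pi\to\SL_n$. It is affine and of finite type over $\Z$, so it is Noetherian and has finite dimension $e$. Every non-empty locally closed subset of $\pp$ contains a closed point of $\pp$, and closed points have finite residue fields. We regard a point $y\in\pp$ as a homomorphism $(\rho,\rho')$ from $\pi$ to $\SL_n\times\SL_n$ over its residue field. If $y$ is closed, this homomorphism has finite image.

For $w\in\pi$, let $Z(w)\subset\pp$ be the closed set on which $\rho(w)$ and $\rho'(w)$ have the same characteristic polynomial. It is unchanged if $w$ is conjugated or inverted. Put
\[
Z=\bigcap_{c\in\cc}Z(c).
\]
Twists about curves in $\cc$ permute $\cc$, so $Z$ is invariant under precomposition with them and with their inverses.

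\begin{lem}\label{lem:Z}
For every $w\in[\pi,\pi]$ one has $Z\subset Z(w)$.
\end{lem}

\begin{proof}
It suffices to check this at a closed point $y=(\rho,\rho')$ of $Z$. Let $G$ be the finite group $y(\pi)$. Then $G/y(N)$ is a finite quotient of $Q$, so $y(N)=G$. Hence $y(w)=y(w')$ for some $w'\in[N,N]$.

Up to sign, the coefficients of a characteristic polynomial are the traces of the exterior powers. For each $i$, apply Lemma \ref{lem:span} to $(\wedge^i\rho,\wedge^i\rho')$, with $A$ the product of the two matrix algebras and $\tau$ the difference of the two traces. This shows that $y\in Z(w')$, and so $y\in Z(w)$.
\end{proof}

\begin{pro}\label{pro:separate}
There is an admissible sequence $c_1,\dots,c_L$ with the following property. For every non-zero $p\in\Q[t_1,\dots,t_L]$ and every $k_0$, there is a $k\in\Z^L$ such that $p(k)\ne0$, all $|k_j|>k_0$, and
\begin{equation}\label{eq:separate}
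\bigcap_{j=1}^L Z\big(\varphi_{j-1}(c_j)\big)\ \subset\ Z .
\end{equation}
\end{pro}

\begin{proof}
Since $\pp$ is Noetherian, $Z$ is the intersection of finitely many of the sets $Z(c)$ with $c\in\cc$. By Lemma \ref{lem:admissible} there is an admissible sequence $c_1,\dots,c_{s+1}$ with $Z=Z(c_1)\cap\dots\cap Z(c_s)$. Its first and last terms agree, so it extends with period $s$ to an admissible sequence of length $L=(e+1)s+1$. For $0\le t\le e$, call the indices $ts<j\le(t+1)s$ the $t$-th \emph{block}.

We choose the $k_j$ one block at a time. Once $k_1,\dots,k_{ts}$ are chosen, the locally closed set
\[
Y_t=\bigcap_{j\le ts}Z\big(\varphi_{j-1}(c_j)\big)\ \setminus\ Z
\]
is determined; here $Y_0=\pp\setminus Z$. Select a closed point of $\pp$ in each irreducible component of $Y_t$. Let $r$ be a positive common multiple of the orders of the images of these finitely many points.

Choose the $k_j$ in the $t$-th block to be multiples of $r$ with $|k_j|>k_0$. The set of such choices is Zariski dense. So we can also require that $p$ remains a non-zero polynomial in the other variables after all the values chosen so far are substituted.

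Let $y$ be one of the selected points. Since $y\notin Z$, also $y\circ\varphi_{ts}\notin Z$. So $y\circ\varphi_{ts}\notin Z(c_j)$ for some $j$ in the $t$-th block. By \eqref{eq:twist} and the choice of $r$,
\[
y\circ\varphi_{j-1}=y\circ\varphi_{ts}.
\]
Hence $y\notin Z(\varphi_{j-1}(c_j))$, and $y\notin Y_{t+1}$.

Thus $Y_{t+1}$ is a closed subset of $Y_t$ that contains no irreducible component of $Y_t$. It is therefore empty or of smaller dimension. As $\dim Y_0\le e$, the set $Y_{e+1}$ is empty, which proves \eqref{eq:separate}. Finally, choose $k_L$ with $|k_L|>k_0$ and $p(k)\ne0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take the admissible sequence of Proposition \ref{pro:separate}, and let $E$ be the corresponding link exterior. Let $p$ be the polynomial of Lemma \ref{lem:filling}. Choose $k$ as in Proposition \ref{pro:separate}. By Proposition \ref{pro:haken}, $M_k$ is a hyperbolic Haken homology sphere when $k_0$ is large, and letting $k_0\to\infty$ gives infinitely many manifolds.

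Let $\F$ be algebraically closed, and let $C$ be an irreducible component of $\mathrm{Hom}(\pi_1(M_k),\SL_n(\F))$. Consider the tautological representation over an algebraic closure of the function field $\F(C)$. Suppose that some coefficient $a$ of the characteristic polynomial of some $\lambda_j$ is not constant on $C$. The valuation of $\F(a)$ that is trivial on $\F$ and has $v(a)=-1$ extends to a real valuation of that algebraic closure. Some eigenvalue of $\lambda_j$ then has negative valuation, contradicting Lemma \ref{lem:filling}. So the characteristic polynomials of all the $\lambda_j$ are constant on $C$.

Let $\rho,\rho'\in C$, and pull them back to $\pi$. Since $\varphi_{j-1}(c_j)$ maps to a conjugate of $\lambda_j$, the pair $(\rho,\rho')$ lies in the left-hand side of \eqref{eq:separate}, and hence in $Z$. The group $\pi_1(M_k)$ is perfect, so $[\pi,\pi]$ maps onto it. By Lemma \ref{lem:Z}, $\rho$ and $\rho'$ have the same characteristic polynomial on every element of $\pi_1(M_k)$. By the Brauer--Nesbitt theorem, their semisimplifications are conjugate.

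There are finitely many components $C$, so $X_n(M_k,\F)$ is finite. For $m\le n$, adding trivial summands gives an injection of $X_m(M_k,\F)$ into $X_n(M_k,\F)$. This proves the theorem.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BL} H.~Bass and A.~Lubotzky, \emph{Nonarithmetic superrigid groups: counterexamples to Platonov's conjecture}, Ann. of Math. 151 (2000), 1151--1173.

\bibitem{BZ} S.~Boyer and X.~Zhang, \emph{On Culler--Shalen seminorms and Dehn filling}, Ann. of Math. 148 (1998), 737--801.

\bibitem{CKT} A.~Casella, C.~Katerba and S.~Tillmann, \emph{Ideal points of character varieties, algebraic non-integral representations, and undetected closed essential surfaces in 3--manifolds}, Proc. Amer. Math. Soc. 148 (2020), 2257--2271.

\bibitem{CT} E.~Chesebro and S.~Tillmann, \emph{Not all boundary slopes are strongly detected by the character variety}, arXiv:math/0510418.

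\bibitem{CCGLS} D.~Cooper, M.~Culler, H.~Gillet, D.~Long and P.~Shalen, \emph{Plane curves associated to character varieties of 3--manifolds}, Invent. Math. 118 (1994), 47--84.

\bibitem{CS} M.~Culler and P.~Shalen, \emph{Varieties of group representations and splittings of 3--manifolds}, Ann. of Math. 117 (1983), 109--146.

\bibitem{DT} N.~Dunfield and W.~Thurston, \emph{Finite covers of random 3--manifolds}, Invent. Math. 166 (2006), 457--521.

\bibitem{FKN} S.~Friedl, T.~Kitayama and M.~Nagel, \emph{Representation varieties detect essential surfaces}, arXiv:1604.00584.

\bibitem{GMT} G.~Garden, B.~Martin and S.~Tillmann, \emph{Essential tori in 3--manifolds not detected in any characteristic}, arXiv:2411.15680.

\bibitem{GT} G.~Garden and S.~Tillmann, \emph{An invitation to Culler--Shalen theory in arbitrary characteristic}, arXiv:2411.06859.

\bibitem{HK} T.~Hara and T.~Kitayama, \emph{Character varieties of higher dimensional representations and splittings of 3--manifolds}, arXiv:1410.4295.

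\bibitem{Ha} A.~Hatcher, \emph{On the boundary curves of incompressible surfaces}, Pacific J. Math. 99 (1982), 373--377.

\bibitem{Hi} G.~Higman, \emph{A finitely generated infinite simple group}, J. London Math. Soc. 26 (1951), 61--64.

\bibitem{Ma} B.~Martin, \emph{Reductive subgroups of reductive groups in nonzero characteristic}, J. Algebra 262 (2003), 265--286.

\bibitem{MM} H.~Masur and Y.~Minsky, \emph{Geometry of the complex of curves I: hyperbolicity}, Invent. Math. 138 (1999), 103--149.

\bibitem{Mi} J.~Milnor, \emph{Introduction to algebraic $K$--theory}, Princeton University Press, 1971.

\bibitem{Mo} K.~Motegi, \emph{Haken manifolds and representations of their fundamental groups in $\SL(2,\C)$}, Topology Appl. 29 (1988), 207--212.

\bibitem{SZ} S.~Schanuel and X.~Zhang, \emph{Detection of essential surfaces in 3--manifolds with $\SL_2$--trees}, Math. Ann. 320 (2001), 149--165.

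\bibitem{Se} J.-P.~Serre, \emph{Trees}, Springer, 1980.

\bibitem{Th1} W.~Thurston, \emph{The geometry and topology of three-manifolds}, Princeton lecture notes, 1979.

\bibitem{Th2} W.~Thurston, \emph{Three dimensional manifolds, Kleinian groups and hyperbolic geometry}, Bull. Amer. Math. Soc. 6 (1982), 357--381.

\bibitem{Th3} W.~Thurston, \emph{On the geometry and dynamics of diffeomorphisms of surfaces}, Bull. Amer. Math. Soc. 19 (1988), 417--431.

\bibitem{Ti} S.~Tillmann, \emph{Boundary slopes and the logarithmic limit set}, Topology 44 (2005), 203--216.

\bibitem{Vi} E.~Vinberg, \emph{On invariants of a set of matrices}, J. Lie Theory 6 (1996), 249--269.

\bibitem{Wa} F.~Waldhausen, \emph{On irreducible 3--manifolds which are sufficiently large}, Ann. of Math. 87 (1968), 56--88.

\end{thebibliography}

\end{document}
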